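\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\sc Proof}:}{{\hfill $\Box$}\medskip}
\newenvironment{proofof}[1]{\noindent{\sc Proof of #1}:}{{\hfill $\Box$}\medskip}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\title{Conjugacy in two-dimensional Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a constructive, polynomial time solution to the conjugacy problem in all two-dimensional Artin groups, and hence in all Artin groups of large type. One algorithm and one polynomial serve for the whole class, with the presentation as part of the input. The algorithm finds and compares axes in the Deligne complex. Without the restriction on the dimension, we show that this uniform problem is PSPACE-hard.
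\end{abstract}

\section{Introduction}

The conjugacy problem was solved for Artin groups of extra-large type by Appel and Schupp \cite{AS}, and for those of large type by Appel \cite{Appel}. Holt and Rees \cite{HR} then showed that, in the extra-large case, it can be solved in cubic time. Later Huang and Osajda \cite{HO19} solved the problem in all two-dimensional Artin groups, but gave no polynomial bound. Here we prove such a bound for that whole class, and the bound is uniform in the group.

\begin{theorem}\label{thm:main}
There is an algorithm that, given the presentation of a two-dimensional Artin group $G$ and words $u,v$ over its generators, decides whether $u$ and $v$ are conjugate in $G$, and if so finds a conjugator. Its running time is bounded by a polynomial in the total length $N$ of the presentation and the words. The polynomial does not depend on $G$.
\end{theorem}

Unless P${}={}$PSPACE, no such theorem holds for all Artin groups.

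\begin{theorem}\label{thm:hard}
The conjugacy problem for Artin groups, with the presentation as part of the input, is PSPACE-hard. This remains true when every label is $2$ or $3$ and each input word is a product of distinct commuting generators. The same holds for Coxeter groups.
\end{theorem}

An Artin group $G$ has a finite generating set $X$ and a {\em label} $m_{st}=m_{ts}\in\{2,3,\ldots,\infty\}$ for each pair of distinct $s,t\in X$. For each finite label it has the relation $sts\cdots=tst\cdots$, with $m_{st}$ letters on each side. It has {\em large type} if all labels are at least $3$, and {\em extra-large type} if they are all at least $4$. It is {\em two-dimensional} if
\[ 1/m_{rs}+1/m_{st}+1/m_{tr}\le 1\quad\hbox{for all distinct } r,s,t\in X. \]
This class contains the groups of large type, the triangle-free groups, and every three-generator Artin group whose Coxeter group is infinite.

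The word problem in two-dimensional Artin groups was solved by Chermak \cite{Chermak}, and in each fixed group it can be solved in quadratic time \cite{BCHMR}. Groups of large type are biautomatic \cite{HO20}, but the general algorithm for conjugacy in a biautomatic group takes exponential time. Conjugacy in a right-angled Artin group can be decided in linear time \cite{CGW}. We know of no published polynomial bound that covers all groups of large type. Our exponent is large, so we do not improve on \cite{HR} for a fixed group of extra-large type. We also do not settle whether each fixed Artin group of higher dimension has a polynomial time algorithm.

We work in the Deligne complex $D$, which Charney and Davis \cite{CD} proved to be CAT(0) for these groups. Fixed sets, flats and unions of axes in $D$ have been studied by Crisp \cite{Crisp}, Martin and Przytycki \cite{MP}, Vaskou \cite{Vaskou}, and Martin and Vaskou \cite{MV}. The qualitative picture in Sections~\ref{sec:elliptic} and~\ref{sec:hyperbolic} is in essence theirs, although we prove what we need. Shortening a path by local moves, and unfolding sequences of cells, are standard in geodesic algorithms; see \cite{HS,EM,Hayashi}.

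There are two main difficulties. First, $D$ is not locally finite, so we have to find an axis in polynomially many steps while controlling the words that name its cells. Second, an element can have many axes, and we have to show that only polynomially many of them are essentially different.

Section~\ref{sec:background} contains the background, and Section~\ref{sec:dihedral} deals with two-generator groups. Section~\ref{sec:axes} shows how to find a fixed point or an axis. Sections~\ref{sec:elliptic} and~\ref{sec:hyperbolic} treat conjugacy in those two cases. Section~\ref{sec:complexity} bounds the running time, and Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}. Throughout, $\ell\ge1$ is an upper bound for $|u|$ and $|v|$, with $\ell\le N$. The letter $C$ denotes an absolute constant whose value may change, and all polynomials and implied constants are independent of $G$.

\medskip
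\begin{proofof}{Theorem~\ref{thm:main}}
We set out the algorithm here and justify its steps in the later sections. Let $g,g'$ be the elements represented by $u,v$.

Using Proposition~\ref{prop:axis}, we find for each of $g,g'$ either a fixed vertex in $D$ or an axis. If one has a fixed vertex and the other an axis, they are not conjugate. If both have fixed vertices, then Proposition~\ref{prop:elliptic} reduces the question to two-generator groups.

Suppose that both have axes. By Lemmas~\ref{lem:bands} and~\ref{lem:find} we can tell whether each axis is unique. If exactly one of them is, then $g$ and $g'$ are not conjugate. If both are, then Proposition~\ref{prop:narrow} gives a short list of elements that contains a conjugator if one exists, and we test each of them.

Otherwise both elements have axes that avoid the vertices of $D$. Such an axis spells out a cyclic word, its {\em pattern}, and $g,g'$ are conjugate if and only if any chosen pattern of $g'$ is also a pattern of $g$. We list the patterns of $g$ by moving an axis sideways. There are polynomially many by Proposition~\ref{prop:count}, and a matching pattern yields a conjugator.

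The running time is bounded in Proposition~\ref{prop:complexity}.
\end{proofof}

\section{Background on Artin groups}\label{sec:background}

For $T\subseteq X$, let $G_T$ be the subgroup generated by $T$. By \cite{Lek}, it is the Artin group on $T$, and $G_T\cap G_{T'}=G_{T\cap T'}$. We write $G(m)$ for the {\em dihedral} Artin group with generators $s,t$ and finite label $m$. The exponent sum of a word depends only on the element that it represents, and is invariant under conjugation. A {\em syllable} of a freely reduced word is a maximal subword that is a power of a generator.

For a freely reduced word $w$ over $\{s,t\}$, let $p(w)$ be the length of its longest positive alternating subword, or $m$ if that is smaller. Define $n(w)$ in the same way using negative alternating subwords.

\begin{proposition}\cite[Proposition 4.3]{MM}\label{prop:MM}
Let $m\ge3$. Then $w$ is geodesic in $G(m)$ if and only if $p(w)+n(w)\le m$. If the inequality is strict, then no other geodesic represents the same element.
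\end{proposition}

Since $p(w)+n(w)$ is at most the number of syllables of $w$, we have the following, which is obvious when $m=2$.

\begin{corollary}\label{cor:short}
A freely reduced word with at most $m$ syllables is geodesic in $G(m)$.
\end{corollary}

\begin{lemma}\cite[Lemma 6]{AS}\label{lem:AS}
A word $s^{k_1}t^{k_2}\cdots t^{k_{2q}}$ with $0<q<m$ and all $k_i\ne0$ is non-trivial in $G(m)$.
\end{lemma}

From now until Section~\ref{sec:hard}, $G$ is two-dimensional. The {\em Deligne complex} $D$ is the simplicial complex of chains in the poset of cosets $hG_T$, where $T$ is empty, a singleton, or a pair with finite label. It is simply connected \cite{CD}. The vertex $hG_T$ has {\em rank} $|T|$. Let $K$ be the subcomplex spanned by the subgroups $G_T$, whose vertices we identify with the sets $T$. The translates $hK$ are called {\em chambers}, and each cell of $D$ is a translate of exactly one cell of $K$.

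If $T(f)$ is the smallest vertex of a cell $f$ of $K$, then the stabiliser of $f$ is $G_{T(f)}$, and it fixes $f$ pointwise. A translate of an edge $(\{s\},\{s,t\})$ is a {\em wall edge of type $s$}. All other edges, and all triangles, have trivial stabilisers.

For finite $m_{st}$, let $\mu_{st}$ be the largest of $2,3,4,6$ that does not exceed $m_{st}$. We make $(\emptyset,\{s\},\{s,t\})$ a Euclidean triangle with a right angle at $\{s\}$ and angle $\pi/(2\mu_{st})$ at $\{s,t\}$, and we give every edge $(\emptyset,\{s\})$ length $1$. This is the metric of \cite{CD} with $m_{st}$ replaced by $\mu_{st}$, so that only four shapes of triangle occur. The links are as follows, where a {\em wall direction} is the direction of a wall edge.

\begin{itemize}
\item[(0)] The link at $\emptyset$ is the graph $\Gamma$ with vertex set $X$ and an edge of length $\pi-\pi/\mu_{st}$ for each finite label. The midpoints of these edges are the directions to vertices of rank $2$.
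\item[(1)] The link at $\{s\}$ is a complete bipartite graph with edges of length $\pi/2$. One part is $\langle s\rangle$, and the other consists of a wall direction for each $t$ with $m_{st}<\infty$.
\item[(2)] The link at $\{s,t\}$ has the wall directions $a\langle s\rangle$ and $a\langle t\rangle$ as vertices, joined by an edge of length $\pi/\mu_{st}$ for each $a\in G_{\{s,t\}}$. The midpoints are the directions to vertices of rank $0$.
\end{itemize}

Every circuit in a link has length at least $2\pi$. In case (2) this is Lemma~\ref{lem:AS}. In case (0) a shorter circuit would be a triangle with values of $\mu$ equal to $(2,2,\mu)$, $(2,3,3)$ or $(2,3,4)$, and its labels would violate two-dimensionality. So $D$ is CAT(0) \cite[Chapter II.5]{BH}.

Paths in links are always assumed not to backtrack. Consider two directions at a vertex $hG_{\{s,t\}}$, lying in the chambers $hK$ and $haK$. A path between them that meets $q$ wall directions, counting its ends, gives an equation
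\begin{equation}\label{eq:link}
a=z_1^{k_1}\cdots z_q^{k_q}.
\end{equation}
Here the $z_j$ are alternately $s$ and $t$, and $z_j^{k_j}$ is the change of chamber at the $j$-th wall direction. The exponents are non-zero, except possibly at an end of the path. The path can be recovered from the equation and the two directions. If its length is less than $\pi$, then $q\le\mu_{st}$. If its length is $\pi$, then $q\le\mu_{st}+1$, with equality only when both ends are wall directions.

Since the shapes come from a fixed finite list, a geodesic of length $L$ passes through $O(L+1)$ cells \cite[Chapter I.7]{BH}. There is also an absolute constant $\epsilon>0$ such that the ball of radius $2\epsilon$ about any vertex is a ball in the Euclidean cone on its link, and contains no other vertex.

We compute exactly in the field $\F=\mathbb{Q}(e^{\pi i/24})$, which has degree $16$. Suppose that we {\em unfold} a sequence of $k$ successively adjacent triangles into the complex plane, starting with an edge on the real axis. The difference of any two vertices is then a sum of $O(k)$ terms from a fixed finite subset of $\F$. The cross product of two such vectors lies in $\F$, has bounded denominator, and has all its Galois conjugates of size $O(k^2)$. Taking its norm, we see that
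\begin{equation}\label{eq:gap}
\hbox{such a cross product is zero or has absolute value at least }(Ck)^{-30}.
\end{equation}
In particular, questions of incidence and of the comparison of angles in an unfolding can be decided in polynomial time.

\section{Dihedral Artin groups}\label{sec:dihedral}

Let $m\ge3$ and $y=st$. If $m$ is odd then $G(m)=\langle x,y\mid x^2=y^m\rangle$, where $x=y^{(m-1)/2}s$. If $m$ is even then $G(m)=\langle s,y\mid sy^{m/2}=y^{m/2}s\rangle$. The centre $Z$ is generated by $y^m$ or $y^{m/2}$ respectively, and $G(m)/Z$ is a free product of two cyclic groups. The following is the algorithm of \cite[Section 3]{HR}, with attention to its dependence on $m$.

\begin{proposition}\label{prop:dihedral}
The word problem in $G(m)$, and the constructive conjugacy problem, can be solved in time polynomial in $m$ and the lengths of the words.
\end{proposition}
\begin{proof}
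The case $m=2$ is clear. Otherwise, non-trivial elements of $Z$ have non-zero exponent sum. So two elements are equal, or conjugate, exactly when their images in $G(m)/Z$ are and their exponent sums agree. Each letter becomes $O(m)$ letters in the free product, where both problems are solved by normal forms.
\end{proof}

The next lemma is a form of the known description of the shortest relations in $G(m)$; compare \cite{Crisp,MP}.

\begin{lemma}\label{lem:opposite}
If $s^{k_1}t^{k_2}\cdots t^{k_{2m}}=1$ in $G(m)$, with all $k_i\ne0$, then $k_{i+m}=-k_i$ for all $i$ modulo $2m$.
\end{lemma}
\begin{proof}
We may assume that $m\ge3$. Let $w$ consist of any $m$ cyclically consecutive syllables. It represents the same element as the inverse of the remaining $m$ syllables, which is a different word. Both are geodesic by Corollary~\ref{cor:short}. So $|w|$ is half the length of the relator for every such $w$, and it follows that $|k_{i+m}|=|k_i|$.

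By Proposition~\ref{prop:MM} we also have $p(w)+n(w)=m$. So the positive syllables of $w$ are consecutive, and so are the negative ones. Hence each maximal cyclic run of syllables of one sign has at least $m-1$ members. The exponent sum is zero, so the number of runs is positive and even. As $4(m-1)>2m$, there are exactly two. A run of $m+1$ syllables would contain more than half of the letters, which is impossible. So both runs have $m$ syllables, and $k_i,k_{i+m}$ have opposite signs.
\end{proof}

\begin{lemma}\label{lem:bounds}
Let $a,b\in G(m)$ and $r\in\{s,t\}$.
\begin{itemize}
\item[(1)] Suppose that $ara^{-1}\ne s$. If $s^ia=br^j$, then $|i|\le|a|+|b|+1$. In particular $\langle s\rangle\cap a\langle r\rangle a^{-1}=1$.
\item[(2)] Suppose that $a=z_0^{k_0}\cdots z_m^{k_m}$, where the $z_q$ alternate between the generators and $k_1,\ldots,k_{m-1}$ are non-zero. Then $|k_q|\le|a|+m$ for $0<q<m$.
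\end{itemize}
\end{lemma}
\begin{proof}
Again we may assume that $m\ge3$. The presentations above express $G(m)$ as an amalgam or an HNN extension. In the Bass--Serre tree every edge has stabiliser $Z$. The generators $s,t$ are translations of the same length $d\in\{1,2\}$, and their axes pass through the vertex $o=\langle y\rangle$.

Suppose that the axes of two conjugates $c,c'$ of generators share more than $d$ edges. Then one of $c^{\pm1}c'$ fixes an edge, and so lies in $Z$. Non-trivial elements of $Z$ have exponent sum at least $4$ in absolute value, so $c=c'$. Thus the axes of distinct conjugates share at most $d$ edges.

For (1), join the vertices $o$, $s^io$, $s^iao=br^jo$, $bo$, $o$ by geodesics. The first of these has $d|i|$ edges, each of which lies in one of the other three. The second and fourth have at most $d|a|$ and $d|b|$ edges. The third lies on the axis of $brb^{-1}\ne s$, so it shares at most $d$ edges with the first. This gives the bound. If $s^ia=ar^j$, the bound applies to every multiple of $i$, so $i=0$.

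For (2), let $c_q$ be the conjugate of $z_q$ by the prefix that precedes $z_q^{k_q}$. An equality $c_q=c_{q'}$ with $0<q'-q<m$ would be a relation with $2(q'-q)$ syllables, contrary to Lemma~\ref{lem:AS}. The word for $a$ gives a path from $o$ to $ao$, made of segments of the axes of $c_0,\ldots,c_m$. For $0<q<m$, each edge of the $q$-th segment lies in another segment or in $[o,ao]$. Hence $d|k_q|\le md+d|a|$.
\end{proof}

\section{Finding a fixed point or an axis}\label{sec:axes}

A {\em chain} for $g\in G$ consists of a word $h_0$ and a cyclic sequence
\[ (f_1,a_1,e_1,\ \ldots,\ f_k,a_k,e_k) \]
with the following properties. Each $f_i$ is a vertex or an edge of $K$, each $e_i$ is a cell of $K$ containing $f_i$ and $f_{i+1}$, each $a_i$ is a word over $T(f_i)$, and $g=h_0a_1\cdots a_kh_0^{-1}$. The {\em weight} of the chain is $\sum|a_i|$.

We extend the sequence periodically and put $h_i=h_{i-1}a_i$, $F_i=h_if_i$ and $E_i=h_ie_i$ for $i\in\Z$. Then $h_{i+k}=gh_i$, and $E_i$ contains $F_i$ and $F_{i+1}$. We may rotate the sequence, provided that we replace $h_0$ by the appropriate $h_i$.

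A path {\em follows} the chain if it consists of straight segments $[x_i,x_{i+1}]\subseteq E_i$, with $x_i\in F_i$ and $x_{i+k}=gx_i$. Its {\em length} is the length of one period. The chain is a {\em code} for the path if, in addition, each segment has positive length, the $x_i$ are exactly the points where the path meets a vertex or crosses an edge, and $F_i$ and $E_i$ are the smallest cells containing $x_i$ and $[x_i,x_{i+1}]$.

A {\em polygon} is a path that has a code and is locally geodesic away from the vertices of $D$. A polygon of length $L$ has a code with $O(L+1)$ terms. If it contains a vertex, then it is determined by its code. If it is locally geodesic everywhere, then it is a geodesic line translated by $g$, that is, an {\em axis} of $g$.

\begin{proposition}\label{prop:axis}
Given a word of length at most $\ell$ for $g$, we can find in polynomial time either
\begin{itemize}
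\item[(a)] a vertex $T$ of $K$, a word $a$ over $T$ and a word $h$ with $g=hah^{-1}$; or
\item[(b)] a code of weight at most $\ell$ for an axis of $g$.
\end{itemize}
\end{proposition}

We call $g$ {\em elliptic} in case (a) and {\em hyperbolic} in case (b). The cases are exclusive, since an isometry with an axis has no fixed point. With Proposition~\ref{prop:dihedral}, this solves the word problem in polynomial time, uniformly in $G$.

The proof alternates between two operations, neither of which increases the weight.

\begin{lemma}\label{lem:tighten}
Suppose that a chain for $g$ with $k$ terms and weight $\omega$ is followed by a path of length $L$, and let $0<\eta<1$ be rational. In time polynomial in $N$, the size of the chain and $\log(1/\eta)$, we can find either the data of Proposition~\ref{prop:axis}(a), or a code of weight at most $\omega$ for a polygon. The polygon is an axis or has length at most $L+\eta$. The word $h_0$ is lengthened by $O(k\omega)$ letters.
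\end{lemma}
\begin{proof}
If at any stage all the $f_i$ contain a common vertex $T$, then $a_1\cdots a_k$ is a word over $T$, and we stop. Otherwise $k\ge2$, and every path following the chain has positive length. We apply the following moves for as long as possible.
\begin{itemize}
\item If one of $f_i,f_{i+1}$ contains the other, replace $f_i,a_i,e_i,f_{i+1},a_{i+1}$ by the smaller of the two cells and the word $a_ia_{i+1}$.
\item If $f_i$ is an edge, $e_{i-1}=e_i$ and $a_i=_G1$, delete $f_i,a_i,e_i$.
\end{itemize}
Each move reduces $k$. A path following the old chain gives one following the new chain when we omit one of the points $x_j$, and by the triangle inequality within a cell it is no longer. When no move applies, each edge $F_i$ lies in two distinct triangles $E_{i-1},E_i$, and meets each of $F_{i\pm1}$ in at most a vertex.

Suppose that all the $F_i$ are edges. We unfold the $E_i$, so that $g$ induces an isometry of the plane, its {\em holonomy}. We test whether the holonomy translates some line that crosses the interiors of all the $F_i$. For a glide reflection there is one line to test, and for a translation we intersect $k$ open intervals of parallel lines. If there is such a line, it is an axis and the chain is its code.

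In all other cases, consider a shortest path following the chain, chosen with as many $x_i$ at vertices as possible. Let $x_i$ be interior to an edge $F_i$. Neither of $x_{i\pm1}$ is an end of $F_i$, since otherwise we could move $x_i$ to that end without lengthening the path. So, by minimality, the path crosses $F_i$ transversally and is straight in the unfolding of $E_{i-1}\cup E_i$. Since we have excluded a straight line, some $x_i$ is a vertex.

Form a directed graph whose nodes are the pairs $(i,x)$, with $x$ a vertex of $F_i$. Join $(i,x)$ to $(j,x')$, for $i<j\le i+k$, if $F_{i+1},\ldots,F_{j-1}$ are edges and the unfolded segment $[x,x']$ crosses their interiors transversally and in order. There is no condition when $j=i+1$. A walk from some $(i,x)$ to $(i+k,gx)$ gives a path following the chain, and our shortest path arises in this way. We compute the lengths of the arcs to within $\eta/(2k)$ and find a shortest such walk for those approximate lengths. Its true length is at most $L+\eta$.

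The resulting path is a polygon. To obtain its code we replace cells by the appropriate faces, and concatenate the words $a_i$ at consecutive nodes that coincide in $D$. Only rotations alter $h_0$, and $O(k)$ of them are needed.
\end{proof}

\begin{lemma}\label{lem:corner}
Suppose that we have a code of weight at most $\ell$ for a polygon of length $L\le2\ell$. In polynomial time we can decide whether the polygon is an axis. If it is not, we can find a chain for $g$, with $O(\ell)$ terms and no greater weight, that is followed by a path of length at most $L-\eta$. Here $\eta=(C\ell)^{-64}$.
\end{lemma}
\begin{proof}
The polygon fails to be an axis exactly when, at some vertex $x_i$, its incoming and outgoing directions are joined in the link by a path $\gamma$ of length $\theta<\pi$.

At a vertex of rank $0$ or $1$ we can look for $\gamma$ directly. In rank $1$ it meets at most one wall direction, and the chamber changes there by the power $a_i$ of a generator. At a vertex of rank $2$, it gives an equation (\ref{eq:link}) for $a_i$ with $q\le\mu_{st}\le m_{st}$. By Corollary~\ref{cor:short} the right-hand side is geodesic, so its length is at most $|a_i|$. As $q\le6$, there are $O(\ell^6)$ candidates, which we test using Proposition~\ref{prop:dihedral}.

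Suppose that we find $\gamma$. We replace $f_i$ by the edges at $x_i$ whose directions lie on $\gamma$, including its ends, with the triangles traversed by $\gamma$ between them. We attach to each wall edge the corresponding change of chamber, and to the other edges the empty word. If there are no such edges, then $E_{i-1}=E_i$ is a triangle and we simply delete the term. The result is a chain for $g$, and by the previous paragraph its weight has not increased.

Now cut the corner at $x_i$, and at its translates under $\langle g\rangle$, by a chord between the points at distance $\epsilon$ from the vertex. After straightening within cells, this path follows the new chain. The saving in length is at least
\[ 2\epsilon\,(1-\sin(\theta/2))\ \ge\ (\pi-\theta)^2/C. \]

It remains to bound $\pi-\theta$, and we may assume that $\theta>0$. Unfold the triangles traversed by $\gamma$, together with those crossed by the polygon between $x_i$ and the preceding and following vertices. Those two portions of the polygon become vectors $z,z'$ of length at most $2\ell$, at angle $\theta$. There are $O(\ell)$ triangles, so (\ref{eq:gap}) gives $|z||z'|\sin\theta\ge(C\ell)^{-30}$. Hence $\pi-\theta\ge\sin\theta\ge(C\ell)^{-32}$.
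\end{proof}

\begin{proofof}{Proposition~\ref{prop:axis}}
We may assume that the word is non-empty. For each of its letters $s^{\pm1}$, go from the current vertex $hG_\emptyset$ through $h\langle s\rangle$ to $hs^{\pm1}G_\emptyset$. Extended periodically, this is a polygon of length at most $2\ell$, with a code of weight at most $\ell$.

Apply Lemma~\ref{lem:corner}, then Lemma~\ref{lem:tighten} with error $\eta/2$, and repeat. Each round either ends the process or reduces the length by at least $\eta/2$. So there are at most $4\ell/\eta+1$ rounds. Every chain that occurs has $O(\ell)$ terms and weight at most $\ell$, and $h_0$ grows by $O(\ell^2)$ letters in each round.
\end{proofof}

\section{Conjugacy of elliptic elements}\label{sec:elliptic}

Let $T$ be a vertex of $K$. We call $a\in G_T$ {\em thin} if it is trivial or is conjugate within $G_T$ to a power of a generator. That power must be the exponent sum of $a$, so Proposition~\ref{prop:dihedral} decides whether $a$ is thin, and finds the conjugator if it is.

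\begin{proposition}\label{prop:elliptic}
Let $T,T'$ be vertices of $K$, and let $a\in G_T$ and $b\in G_{T'}$.
\begin{itemize}
\item[(1)] If $a$ is not thin, then $a,b$ are conjugate in $G$ if and only if $T=T'$ and they are conjugate in $G_T$.
\item[(2)] For $s,t\in X$ and $k\ne0$, the elements $s^k$ and $t^j$ are conjugate if and only if $j=k$ and $s,t$ are joined in $\Gamma$ by a path with odd labels.
\end{itemize}
\end{proposition}
\begin{proof}
If $a$ is not thin, then $|T|=2$ and $a$ fixes no edge or triangle at the vertex $G_T$. The fixed set of $a$ is convex, so it consists of that vertex alone. If $b=hah^{-1}$, then $hG_T$ is the only vertex fixed by $b$. So $hG_T=G_{T'}$, which proves (1).

For (2), when $m_{st}$ is odd the alternating word of length $m_{st}$ conjugates $s$ to $t$. Conversely, the abelianisation of $G$ is free abelian on the components of the subgraph of $\Gamma$ formed by all the vertices and the edges with odd labels.
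\end{proof}

\section{Conjugacy of hyperbolic elements}\label{sec:hyperbolic}

In this section $g$ is hyperbolic and is represented by a word of length at most $\ell$. We orient its axes in the direction of translation. They all have the same length as polygons, which is at most $2\ell$, and so their codes have $O(\ell)$ terms. Any two axes bound a flat strip that is a union of axes \cite[II.2.13 and II.6.8]{BH}. We call $g$ {\em narrow} if it has only one axis, and {\em wide} otherwise.

A {\em wall axis} is an axis that is a union of wall edges. At a vertex $x_i$ of a wall axis, let the incoming and outgoing edges have types $s$ and $r$. We say that the axis is {\em standard at $x_i$} if $a_ira_i^{-1}=s$. This says that the two edges have the same stabiliser, and it always holds in rank $1$.

A wall axis is {\em standard} if it is standard at all its vertices. Its edges then have a common stabiliser $\langle\sigma\rangle$, where $\sigma$ is a conjugate of a generator. Since $g$ normalises $\langle\sigma\rangle$ and conjugation preserves exponent sums, $g$ commutes with $\sigma$.

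\begin{proposition}\label{prop:narrow}
Let $g,g'$ be narrow, and take codes for their axes with $k,k'$ terms and weight at most $\ell$. If $g,g'$ are conjugate, then $hgh^{-1}=g'$ for some
\[ h=h'_js^qh_i^{-1},\qquad 0\le i<k,\quad 0\le j<k',\quad s\in X,\quad |q|\le2\ell+1. \]
\end{proposition}
\begin{proof}
Any conjugator $h$ maps the axis of $g$ to that of $g'$, preserving orientation. So there is an integer $c$ with $hE_i=E'_{i+c}$ for all $i$. We may multiply $h$ on the right by elements that commute with $g$, and on the left by powers of $g'$. So it is enough to find an expression of the stated form with unrestricted $i$ and $j$.

If some $E_i$ is not a wall edge, then its stabiliser is trivial and $h=h'_{i+c}h_i^{-1}$. If the axis is standard, then $h=h'_cs^qh_0^{-1}$, where $s$ is the type of $E_0$. We may take $q=0$, since $h_0sh_0^{-1}$ commutes with $g$.

Otherwise the axis is a wall axis that is not standard at some $x_i$. With $s,r$ as above, we have $hh_{i-1}=h'_{i+c-1}s^q$ and $hh_i=h'_{i+c}r^{q'}$ for some $q,q'$. So $s^qa_i=a'_{i+c}r^{q'}$, and Lemma~\ref{lem:bounds}(1) gives $|q|\le2\ell+1$.
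\end{proof}

We call an axis {\em regular} if it contains no vertex, and {\em singular} otherwise. For a regular axis every $E_i$ is a triangle, so the elements $h_i$ are determined. Each $a_i$ is trivial or a power of a generator, and we write it in reduced form. The resulting cyclic sequence, with $h_0$ forgotten, is the {\em pattern} of the axis. Let $\Pi(g)$ be the set of patterns of the regular axes of $g$.

Conjugate elements have the same patterns. Conversely, suppose that regular axes of $g$ and $g'$ have the same pattern. After a rotation, $h'_0h_0^{-1}$ conjugates $g$ to $g'$ and maps one code to the other.

If a regular axis has a translation as its holonomy, then the axes with the same code fill an open flat strip of bounded width. We call this strip a {\em band}, and we speak of the code and pattern of the band. Its two boundary lines are singular axes. Codes for them, of the same weight, can be read off from the unfolding. Two distinct bands are {\em adjacent} if they share a boundary axis.

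\begin{lemma}\label{lem:bands}
Let $\alpha$ be an axis of $g$. Then $g$ is wide if and only if $\alpha$ lies in a band or bounds one. Any two bands of $g$ are joined by a finite sequence of successively adjacent bands.
\end{lemma}
\begin{proof}
At a point where a regular axis crosses an edge, the link consists of arcs of length $\pi$ joining two poles, with one arc for each triangle. A path of length $\pi$ between the two directions of the axis uses only the two arcs that contain them. So a flat strip bounded by a regular axis lies, near that axis, in the triangles that the axis crosses. If the strip is a union of axes, then the holonomy is a translation and the nearby axes lie in the same band.

The strip between two axes contains only finitely many vertices modulo $\langle g\rangle$, and hence finitely many singular axes. By the first paragraph, these cut it into bands, or parts of bands at its two sides. Both assertions follow.
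\end{proof}

Let $\alpha$ be a singular axis. A {\em side} of a segment $[x_i,x_{i+1}]$ of $\alpha$ is one of the two halves of $E_i$ if $E_i$ is a triangle, and is a triangle containing $E_i$ if $E_i$ is an edge. A band bounded by $\alpha$ determines a side of each segment. At each vertex of $\alpha$ it also determines a path of length $\pi$ in the link, which runs from the incoming to the outgoing direction, and starts and ends on those sides. Where $\alpha$ crosses an edge, the two sides meet along that edge. Conversely, a $g$-invariant choice of sides and paths with these properties gives a thin flat strip along $\alpha$, and hence a band.

Since circuits in links have length at least $2\pi$, two distinct paths of length $\pi$ with the same ends form a circuit of length exactly $2\pi$. This has the following consequences.
\begin{itemize}
\item[(B1)] A band bounded by $\alpha$ is determined by its side along any one segment. Two such bands give a circuit of length $2\pi$ at every vertex of $\alpha$.
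\item[(B2)] At a vertex of rank $2$ such a circuit gives a relation with $2\mu_{st}$ syllables. So $\mu_{st}=m_{st}$ by Lemma~\ref{lem:AS}, and Lemma~\ref{lem:opposite} applies.
\item[(B3)] If $\alpha$ is standard, then $\langle\sigma\rangle$ is transitive on the sides of a segment. So it is transitive on the bands bounded by $\alpha$, which all have the same pattern.
\end{itemize}
We also note that a path of length $\pi$ that starts at a wall direction ends at one. So an axis that bounds a band and contains a wall edge is a wall axis.

\begin{lemma}\label{lem:find}
Given a code of weight $\omega$ for a singular axis $\alpha$, we can find codes for all the bands bounded by $\alpha$ or, if $\alpha$ is standard, for one of them if there are any. The time taken is polynomial in $N$, $\omega$ and $|h_0|$. The weights of the new codes, and the increase in $|h_0|$, are polynomial in $N$ and $\omega$.
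\end{lemma}
\begin{proof}
Consider a path of length $\pi$ between the directions of $\alpha$ at a vertex $x_i$ of rank $2$, and its equation (\ref{eq:link}) for $a_i$. If $q\le m_{st}$, then all the exponents are at most $|a_i|$ in absolute value, by Corollary~\ref{cor:short}. Otherwise $q=m_{st}+1\le7$ and both ends are wall directions. In that case Lemma~\ref{lem:bounds}(2) bounds all the exponents but the first and last by $|a_i|+6$.

We first list the possible sides of one segment. If some segment is not a wall edge, then it has at most $\max(2,|X|)$ sides. If $\alpha$ is standard, then by (B3) we need to try only one side. Otherwise we use the incoming segment at a vertex $x_i$ where $\alpha$ is not standard. There the equation has the form $a_i=s^jwr^{j'}$, where $j$ specifies the side. We have just bounded $|w|$. Since $wrw^{-1}\ne s$, Lemma~\ref{lem:bounds}(1) gives $|j|\le|w|+|a_i|+1$.

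We continue each of these sides once round $\alpha$. At each vertex there is at most one continuation, which in ranks $0$ and $1$ can be found directly. In rank $2$ we search among the exponents allowed by the first paragraph. If both ends are wall directions, then the first exponent is prescribed by the side, and the last is determined by the exponent sum. So the exponent that specifies the side grows in absolute value by only $O(|a_i|+1)$ at each vertex.

We have a band exactly when the continuation exists throughout and returns to the $g$-translate of the initial side. Its code is obtained by replacing each vertex of $\alpha$ with the edges whose directions are interior to the path found there.
\end{proof}

The next lemma prevents the weight from growing when Lemma~\ref{lem:find} is applied repeatedly.

\begin{lemma}\label{lem:weight}
All the patterns of a wide element have the same weight.
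\end{lemma}
\begin{proof}
By Lemma~\ref{lem:bands} it is enough to compare two bands bounded by the same axis $\alpha$. Each wall edge crossed by $\alpha$ contributes equally to both weights. All other contributions come from wall directions interior to the two paths of length $\pi$ at a vertex of $\alpha$.

The antipodal map of the circuit formed by these paths exchanges their interiors, and takes wall directions to wall directions. It also preserves the absolute values of the exponents. In rank $2$ this is (B2), and in rank $1$ the circuit meets just two wall directions, with opposite exponents. In rank $0$ there are no wall directions.
\end{proof}

\begin{lemma}\label{lem:branch}
Suppose that $\alpha$ bounds at least three bands and is not standard. Then it bounds at most $|X|$ bands, and the other boundary axis of each of them is standard.
\end{lemma}
\begin{proof}
Each segment of $\alpha$ has at least three sides. So it is a wall edge or an edge joining ranks $0$ and $1$.

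Suppose that $\alpha$ is a wall axis. At any vertex of rank $2$, with word $a$, three bands give three equations $a=s^{i_p}w_pr^{j_p}$, for $p=1,2,3$. By (B1) the $i_p$ are distinct, as are the $j_p$. By (B2), for $p\ne p'$ the sequence of exponents of $w_{p'}$ is the reverse of that of $w_p$. Comparing $w_1$ and $w_2$ with $w_3$ shows that $w_1=w_2$. So $s^{i_1-i_2}=w_1r^{j_2-j_1}w_1^{-1}$, and Lemma~\ref{lem:bounds}(1) gives $w_1rw_1^{-1}=s$. Hence $ara^{-1}=s$. Thus $\alpha$ is standard, contrary to assumption.

So all the segments of $\alpha$ are translates of edges $(\emptyset,\{s\})$. A side of such a segment corresponds to a generator $t$ with $m_{st}<\infty$, and there are at most $|X|$ of these. For a given band, $t$ does not change at a vertex of rank $1$. At a vertex of rank $0$, the path of length $\pi$ joins two vertices of $\Gamma$, whose edges have lengths in $[\pi/2,\pi)$. So it consists of two edges with label $2$ that meet at $t$.

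Hence $t$ is the same all along the band, and commutes with every $a_i$. The band is the interior of a row of unit squares. Its other boundary consists of wall edges of type $t$, all fixed by $h_0th_0^{-1}$.
\end{proof}

\section{Complexity}\label{sec:complexity}

\begin{proposition}\label{prop:complexity}
The algorithm in the proof of Theorem~\ref{thm:main} runs in time polynomial in $N$.
\end{proposition}
\begin{proof}
We take the steps in turn.
\begin{enumerate}
\item We apply Proposition~\ref{prop:axis} to $u$ and $v$. This takes polynomial time, so the words that it produces have polynomial length.

\item If $g,g'$ are elliptic, then Proposition~\ref{prop:elliptic} requires a bounded number of applications of Proposition~\ref{prop:dihedral} and a search in $\Gamma$.

\item If they are hyperbolic, we decide whether each is wide. For a regular axis we compute the holonomy, and for a singular axis we use Lemma~\ref{lem:find}. For each wide element this gives the code of one band, of polynomial weight.

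\item If both are narrow, then Proposition~\ref{prop:narrow} gives $O(|X|\ell^3)$ words $h$ of polynomial length. We test each equation $hgh^{-1}=g'$ using Proposition~\ref{prop:axis}.

\item If both are wide, we build a list of bands of $g$ with distinct patterns, starting from the band found in Step 3. For each band on the list, we compute its two boundary axes and apply Lemma~\ref{lem:find} to them. We add to the list any band found whose pattern is new.

The final list contains every pattern of $g$. Indeed, two bands with the same pattern differ by an element that commutes with $g$, so the bands adjacent to them have the same patterns. The claim now follows from (B3) and Lemma~\ref{lem:bands}.

By Proposition~\ref{prop:count} below, the list has polynomial length. By Lemma~\ref{lem:weight}, all its codes have the same weight as the first. So each new word $h_0$ exceeds an earlier one in length by at most a fixed polynomial, and the whole step takes polynomial time.

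\item We compare the pattern found for $g'$ with the rotations of those on the list. If there is a match, we return the conjugator $h'_0h_0^{-1}$.
\end{enumerate}
\end{proof}

\begin{proposition}\label{prop:count}
A wide element $g$ of length at most $\ell$ has $O(|X|+\ell^7)$ patterns.
\end{proposition}
\begin{proof}
Fix a band $B_0$. Given a pattern, choose a shortest sequence $B_0,\ldots,B_r$ of successively adjacent bands that ends at a band with that pattern. Let $\alpha_i$ be the common boundary of $B_{i-1}$ and $B_i$.

The patterns of the $B_i$ are distinct. For if $B_i,B_j$ had the same pattern, with $i<j$, then an element commuting with $g$ would map $B_j$ to $B_i$, and we could shorten the sequence. By (B3), no $\alpha_i$ is standard. Also $\alpha_i\ne\alpha_{i+1}$, since otherwise we could omit $B_i$.

If some $\alpha_i$ bounds three or more bands, then Lemma~\ref{lem:branch} forces $r=1$, and there are at most $2|X|$ such sequences. Any other sequence with $r>0$ is determined by $r$ and the choice of $\alpha_1$ among the two boundary axes of $B_0$. So it is enough to prove that $r=O(\ell^7)$.

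Glue the closures of $B_0,\ldots,B_r$ along the $\alpha_i$ to form a Euclidean strip $\Sigma$. By (B1), the link of each interior point maps to a circuit of length $2\pi$. So the map $\Sigma\to D$ is a local isometry, and hence an isometric embedding \cite[II.4.14]{BH}. Each $\alpha_i$ has a vertex in each period, and vertices are at least $2\epsilon$ apart. Comparing areas, we see that it is enough to prove that $\Sigma$ has width $O(\ell^6)$.

Let $\Sigma'$ be the strip obtained by removing a sufficiently large margin, of absolutely bounded width, from each side of $\Sigma$. We may assume that $\Sigma'$ is wider than any given absolute constant. We show that it is covered by a regular tiling, and that the group elements labelling this tiling are periodic.

The triangles of $\Sigma$ around a vertex of rank $0$ in or near $\Sigma'$ form a {\em tile}, which corresponds to a circuit of length $2\pi$ in $\Gamma$. That circuit is either a triangle with $\sum1/\mu_{st}=1$, or a $4$-cycle with all labels $2$. Accordingly the tile is a Euclidean triangle or square, with inradius $1$. Each of its sides consists of two wall edges of the same type, and the angle between sides of types $s$ and $t$ is $\pi/\mu_{st}$.

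At the midpoint of a side of type $s$, the link in $\Sigma$ is a circuit with four edges. So the two tiles that share this side agree in the types of the sides next to it, and in the angles at its ends. They are therefore mirror images, and if they are triangles then the reflection preserves all three types. Thus $\Sigma'$ is covered by part of the tiling of the plane generated by reflections in the sides of one tile. The sides of this tiling lie on at most six families of equally spaced parallel lines.

Choose a transverse orientation for each family. Crossing a side of type $s$ in the positive direction changes the chamber from $hK$ to $hs^kK$, and we call $k$ the {\em exponent} of the side. By (B2) and Lemma~\ref{lem:opposite}, the exponent is constant along each line within $\Sigma'$. For square tiles the type is also constant along each line. For triangular tiles the types are invariant under the whole reflection group.

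The element $g$ acts on $\Sigma$ as a translation of length at most $2\ell$, and preserves the tiling, the types and the exponents. Call a line {\em transverse} if it is not parallel to this translation. Then $g$ shifts the $j$-th family of transverse lines by $d_j$ places, where $0<|d_j|\le C\ell$.

Choose a translation $\tau_0$ in the reflection group that has bounded length and is not parallel to $g$. Let $\tau$ be its power with exponent $\prod_j|d_j|$, so that $\tau$ has length $O(\ell^6)$. It shifts the $j$-th family by a multiple of $d_j$ places, just as some power of $g$ does. So $\tau$ preserves the exponents of all transverse lines, and for square tiles it also preserves their types. For triangular tiles it preserves all types, since it lies in the reflection group.

Now let $\lambda$ be a line of the tiling that lies in $\Sigma'$ and is parallel to $g$. It is one of the $\alpha_i$, so it is not standard at some vertex $x$ of rank $2$. This cannot happen when the label at $x$ is $2$, so the tiles are triangles. Let $k$ be the exponent of $\lambda$, and let $s,s'$ be the types of its incoming and outgoing edges at $x$. The two half-turns about $x$ give an equation
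\[ s^kw'=w(s')^k,\qquad\hbox{with } ws'w^{-1}\ne s, \]
where the words $w,w'$ are read from the transverse lines through $x$.

Suppose that $\tau\lambda$ also lies in $\Sigma'$, and has exponent $k'$. Then the same equation holds at $\tau x$, with $k'$ in place of $k$. So $s^{k-k'}=w(s')^{k-k'}w^{-1}$, and Lemma~\ref{lem:bounds}(1) gives $k=k'$.

We have shown that $\tau$ preserves all types and exponents wherever the comparison can be made within $\Sigma'$. If $\Sigma'$ were wider than the length of $\tau$ by more than a suitable constant, it would contain some band $B_i$ together with $\tau B_i$. The latter would be another of our bands, with the same pattern as $B_i$, which is impossible. So $\Sigma$ has width $O(\ell^6)$.
\end{proof}

\section{Artin groups of higher dimension}\label{sec:hard}

Let $I$ be an independent set of vertices in a finite graph $\Lambda$. A {\em slide} replaces one vertex of $I$ by a neighbour, in such a way that the set remains independent. Deciding whether two independent sets are joined by a sequence of slides is PSPACE-complete \cite{HD,BC}.

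We also need a theorem of Deodhar \cite[Proposition 5.5]{Deodhar}; see also \cite[Section 3.1]{Krammer}. Suppose that an element of a Coxeter group maps the simple roots indexed by $I$ onto those indexed by $J$. Then $J$ is obtained from $I$ by a sequence of moves of the following kind. Choose $t\notin I$ such that the component $T$ of the Coxeter diagram of $I\cup\{t\}$ that contains $t$ has finite type. Then replace $I$ by $(I\cup\{t\})\setminus\{w_Ttw_T\}$, where $w_T$ is the longest element of $\langle T\rangle$.

\medskip
\begin{proofof}{Theorem~\ref{thm:hard}}
Given $\Lambda$, let $X$ be its vertex set, and put $m_{st}=3$ if $s,t$ are adjacent and $m_{st}=2$ otherwise. Let $G$ and $W$ be the associated Artin and Coxeter groups. For an independent set $I$, let $g_I\in G$ be the product of its elements. We show that the following are equivalent, which proves the theorem:
\begin{itemize}
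\item[(i)] $I$ and $J$ are joined by a sequence of slides;
\item[(ii)] $g_I$ and $g_J$ are conjugate in $G$;
\item[(iii)] their images are conjugate in $W$.
\end{itemize}

If a slide replaces $s$ by $t$, then $sts$ conjugates $s$ to $t$ and commutes with the rest of $I$. So (i) implies (ii), and clearly (ii) implies (iii).

Assume (iii). In the geometric representation of $W$, the simple roots indexed by $I$ are orthonormal, and they span the $(-1)$-eigenspace of $g_I$. Up to sign they are the only roots in that space. So a conjugator maps them, up to sign, onto the simple roots indexed by $J$. Multiplying it by an element of the subgroup generated by $I$ corrects the signs, and then Deodhar's theorem applies.

When a move is applied to an independent set, $T$ is a star with centre $t$. Having finite type, it is $A_1$, $A_2$, $A_3$ or $D_4$. In type $A_2$ the move is a slide. In the other three types $w_T$ commutes with $t$, and the move does nothing. So (i) holds.
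\end{proofof}

\end{document}
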